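\documentclass[final,1p,times]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\tE}{\widetilde{\mathrm{E}}}

\begin{document}

\begin{frontmatter}
\title{Singular metrics of constant $Q$-curvature and the strong form of the Chang--Yang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact threshold for symmetry in two Liouville equations of order $n$. First, for every $n\ge3$ and every $\alpha\ge\frac12$, $\alpha\ne1$, all solutions of
\[
\alpha P_nu+(n-1)!\Big(1-\frac{e^{nu}}{\int_{\Sp^n}e^{nu}d\xi}\Big)=0\quad\text{on }\Sp^n
\]
are constant. Neither stability nor symmetry is assumed, so this is the strong form of the generalized Chang--Yang conjecture. Second, we consider metrics of constant positive $Q$-curvature on $\R^n\setminus\{0\}$ with conical singularities of order $\beta>0$. For $n\ge20$, they are all radial if and only if $\beta\le1$. Nonradial metrics exist for every $\beta>1$ when $n\ge5$, and for every $\beta>1$ outside a discrete set when $n=3,4$. The main tool is a maximum principle that compares the one-dimensional marginals of the volume measure with those of a sphere of lower dimension.
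\end{abstract}
\end{frontmatter}

\section{Introduction}

A conformal metric $e^{2u}|dx|^2$ on $\R^n\setminus\{0\}$, $n\ge3$, with finite volume and nonzero constant $Q$-curvature is given, after scaling, by a solution of
\begin{equation}\label{sing}
(-\Delta)^{n/2}u=\pm e^{nu}\quad\text{on }\R^n\setminus\{0\},\qquad \Lambda:=\int_{\R^n}e^{nu}dx<\infty .
\end{equation}
Put $\Lambda_1=(n-1)!|\Sp^n|$ and
\[
v(x)=\pm\frac{2}{\Lambda_1}\int_{\R^n}\ln\Big(\frac{1+|y|}{|x-y|}\Big)e^{nu(y)}dy .
\]
Following work on entire solutions \cite{Lin,Ma,Hy} and on logarithmic singularities \cite{HMM}, the asymptotics of all solutions were found by K\"onig and Laurain for the positive sign, and by K\"onig and Wang for the negative sign.\vspace{0.2cm}

\noindent\textbf{Theorem A} \cite{KL,KW}. \textit{Every solution of \eqref{sing} has the form
\[
u(x)=v(x)+p(x)+q\Big(\frac{x}{|x|^2}\Big)+\beta\ln|x|,
\]
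with $\beta\in\R$ and polynomials $p,q$ that are bounded above and have degree at most $n-1$. For the negative sign, $p$ and $q$ are never both constant.}\vspace{0.2cm}

This theorem attaches data to each metric. It does not identify the metrics that have given data. The basic case is that of constant $p$ and $q$, which can occur only for the positive sign. We then call $u$ a \emph{conical solution of order $\beta$}. Equivalently, $u-\beta\ln|x|$ is a normal solution of $(-\Delta)^{n/2}w=|x|^{n\beta}e^{nw}$.

Negative orders can be treated by moving planes; see \cite{AWZ} for $n=4$. For $\beta>0$ that method does not give radial symmetry. In the plane, complex analysis shows that nonradial solutions exist exactly when $\beta$ is an integer \cite{PT}. In higher dimensions the following is known. The volume formula and the existence of a radial solution are due to Hyder, Mancini and Martinazzi, and the rest to H.~Li, T.~Li, Wei and Yang.\vspace{0.2cm}

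\noindent\textbf{Theorem B} \cite{HMM}, \cite[Theorems 1.1--1.5]{LLWY}. \textit{Let $n\ge3$ and $\beta>0$.}

\textit{(i) A conical solution has $\Lambda=(1+\beta)\Lambda_1$. After a dilation, $u(e^t\theta)+t$ is even in $t$ and nonincreasing in $|t|$ for each $\theta\in\Sp^{n-1}$.}

\textit{(ii) There is exactly one radial conical solution $u_0$ up to dilation. The bounded radial solutions of the equation linearized at $u_0$ are the multiples of $1+x\cdot\nabla u_0$.}

\textit{(iii) For each $l\ge2$, the linearized equation has a nontrivial decaying solution of angular degree $l$ for exactly one order $\beta_{n,l}$. These orders exceed $n-2$ and tend to infinity, and a local curve of nonradial solutions bifurcates at each of them.}

\textit{(iv) If $\beta$ is sufficiently small, all conical solutions are radial.}\vspace{0.2cm}

The monotonicity in (i) is part of the moving plane proof in \cite[Section 3]{LLWY}. Statement (iv) is proved by compactness and gives no explicit range. So the order at which symmetry is first lost was not known.

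On $\Sp^n$, a conical solution has constant $Q$-curvature except for two negative point masses at the poles. Spreading this negative mass uniformly over the sphere gives the mean field equation
\begin{equation}\label{mf}
\alpha P_nu+(n-1)!\Big(1-\frac{e^{nu}}{\int_{\Sp^n}e^{nu}d\xi}\Big)=0\quad\text{on }\Sp^n,\qquad \alpha=\frac1{1+\beta}.
\end{equation}
Here $P_n$ is the Paneitz operator of order $n$, and $d\xi$ is the uniform probability measure. Equation \eqref{mf} is the Euler--Lagrange equation in the conjecture of Chang and Yang \cite{CY} and in its generalization to $\Sp^n$. The conjecture says that the constant in the Onofri--Beckner inequality \cite{Be} can be halved when $\int\xi e^{nu}d\xi=0$. Its strong form says that \eqref{mf} has only constant solutions for $\frac12\le\alpha<1$.

For $n=2$ the strong form is a theorem of Gui and Moradifam \cite{GM}, whose proof uses the two-dimensional sphere covering inequality. For $n\ge3$, Wei and Xu \cite{WX} treated $\alpha$ close to $1$, and axially symmetric solutions were studied in \cite{GHX,LWY} and later works. Gui, Li, Wei and Ye \cite{GLWY} recently proved the inequality for all $n\ge3$ by showing that \emph{stable} constrained critical points are constant. To our knowledge, the classification of all solutions has remained open in every dimension $n\ge3$. Our first result settles it.

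\begin{theorem}\label{T1}
Let $n\ge3$ and $\alpha\ge\frac12$, and let $u\in H^{n/2}(\Sp^n)$ solve \eqref{mf}. If $\alpha=1$, assume also that $\int\xi e^{nu}d\xi=0$. Then $u$ is constant.
\end{theorem}

The bound is sharp, since nonconstant solutions exist for $\frac1{n+1}<\alpha<\frac12$; compare \cite{GHX} and the remark at the end of Section 5. The value $\alpha=\frac12$ corresponds to $\beta=1$, that is, to twice the volume of the round sphere. The next two theorems show that the singular problem has the same threshold.

\begin{theorem}\label{T2}
Let $n\ge20$ and $0<\beta\le1$. Then every conical solution of order $\beta$ is radial, and hence unique up to dilation.
\end{theorem}

\begin{theorem}\label{T3}
Let $n\ge3$ and $\beta>1$. If $n\in\{3,4\}$, assume that $\beta\ne\beta_{n,l}$ for all even $l$. Then there is a nonradial conical solution of order $\beta$.
\end{theorem}

Thus for $n\ge20$ symmetry is lost exactly at $\beta=1$, well before the first bifurcation point. In contrast with the plane, it holds at $\beta=1$ and fails for every larger order. We have not optimized the number $20$. We expect Theorem \ref{T2} to hold for all $n\ge3$, but we do not prove it for $3\le n\le19$.

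We now outline the rigidity proofs. An integration by parts gives an identity that is quadratic in the volume measure $\rho$. For a convex function $F$, we use this identity at a direction $z$ that maximizes $\int F(z\cdot\xi)\rho\,d\xi$. At such a direction the nonlocal term has a lower bound that involves only the marginal of $\rho$ along $z$. Letting $F$ evolve by a one-dimensional heat flow, we find that every marginal is dominated, in the convex order, by that of a round sphere. For \eqref{mf} this sphere is $\Sp^{n-2}$. The resulting explicit upper bound for $\rho$ is small enough for a spectral gap argument. Identities of this kind are familiar for logarithmic gases. The second moment matrix of $\rho$ is also central in \cite{GLWY}, and we claim no novelty for the identity or for the second moment bound in Lemma \ref{L31}. The comparison of all convex moments is what allows us to dispense with stability.

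Section 2 contains the identity and the comparison principle. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 3, 4 and 5. Three auxiliary lemmas are postponed to Section 6.

Throughout, $n\ge3$ and spheres carry their uniform probability measures. A measure on a sphere is \emph{centered} if its mean is zero.

\section{Preliminary steps}

\subsection{An integral equation and an identity}

On $\Sp^n$ set
\[
G\rho(\xi)=-\int\ln(1-\xi\cdot\eta)\rho(\eta)d\eta .
\]
On spherical harmonics of degree $l\ge1$, the operator $G$ equals $(n-1)!P_n^{-1}$ and has the eigenvalue
\begin{equation}\label{eig}
g_l=\frac{(n-1)!\,(l-1)!}{(l+n-1)!};
\end{equation}
see \cite{Be}. Since $n\ge3$, the second derivatives of the kernel are integrable, so $G:L^\infty\to C^2$ is bounded. Both of our problems take the form
\begin{equation}\label{main}
\rho=Z^{-1}Ke^{NG\rho},\qquad Z=\int Ke^{NG\rho}d\xi .
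\end{equation}
For \eqref{mf}, take $\rho=e^{nu}/\int e^{nu}$, $K=1$ and $N=n/\alpha$.

For a conical solution, identify $x=e^t\theta$ with $\xi=(\xi_0,\dots,\xi_n)=(\tanh t,\theta/\cosh t)$, and define $\rho\,d\xi=\Lambda^{-1}e^{nu}dx$. We have $2|x-y|^2=(1-\xi\cdot\eta)(1+|x|^2)(1+|y|^2)$, so Theorem B(i) gives \eqref{main} with
\begin{equation}\label{K}
N=n(1+\beta),\qquad K=(1-\xi_0^2)^{(N-n)/2}.
\end{equation}
Conversely, each solution of \eqref{main}--\eqref{K} defines in this way a conical solution with $\Lambda=(1+\beta)\Lambda_1$.

We write $\E$ for the expectation when $\xi,\eta$ are independent with density $\rho$. Given a unit vector $z$ and $f\in C^1([-1,1])$, put
\[
a=z\cdot\xi,\qquad b=z\cdot\eta,\qquad \delta_f=\tfrac12\big(f(a)-f(b)\big)(a-b).
\]

\begin{lemma}\label{L21}
Let $K\in C(\Sp^n)\cap W^{1,1}(\Sp^n)$ be positive almost everywhere, let $N>0$, and let $\rho$ solve \eqref{main}. Then $\rho$ is bounded and
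\begin{equation}\label{loop}
\E\Big[(1-a^2)f'(a)+(N-n)af(a)+f(a)\nabla a\cdot\nabla\ln K\Big]=N\,\E\frac{\delta_f}{1-\xi\cdot\eta}.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{BM}, applied to a constant sequence, gives $\rho\in L^2$. Hence $G\rho$ and $\rho$ are bounded, and $G\rho\in C^2$. We have $\nabla a=z-a\xi$, and therefore
\[
\operatorname{div}(f(a)\nabla a)=(1-a^2)f'(a)-naf(a),\qquad
\nabla a\cdot\nabla G\rho=a-\int\frac{a-b}{1-\xi\cdot\eta}\rho(\eta)d\eta .
\]
Insert these formulas in $\int\operatorname{div}(\rho f(a)\nabla a)d\xi=0$ and symmetrize the double integral.
\end{proof}

\subsection{Comparison with a round sphere}

In this subsection $\rho$ is any centered probability density on a unit sphere, and $m<1$ is the largest eigenvalue of $\E[\xi\otimes\xi]$. We call $(z,f)$ a \emph{balanced pair} if $f$ is nondecreasing and $\E[f(a)\xi]$ is a multiple of $z$. For example, if $F\in C^2$ is convex and $z$ maximizes $\E F(z\cdot\xi)$, then $(z,F')$ is balanced. In particular, an eigenvector for $m$ and $f(a)=a$ form a balanced pair.

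\begin{lemma}\label{L22}
For a balanced pair one has $\delta_f\ge0$ and
\[
\E\delta_f=\E[af(a)],\qquad -\E[\delta_f\,\xi\cdot\eta]\le m\,\E[af(a)],\qquad
\E\frac{\delta_f}{1-\xi\cdot\eta}\ge\frac{\E[af(a)]}{1+m}.
\]
\end{lemma}

\begin{proof}
Expanding $\delta_f$ and using $\E\xi=0$ gives the first formula. It also gives
\[
-\E[\delta_f\,\xi\cdot\eta]=\E[f(a)\xi]\cdot\E[b\eta]=\E[af(a)]\,\E b^2,
\]
because $\E[f(a)\xi]=\E[af(a)]z$. The last claim follows from the first two by the Cauchy--Schwarz inequality.
\end{proof}

For $d\ge1$, let $\sigma_d$ be the probability measure on $[-1,1]$ proportional to $(1-a^2)^{d/2-1}da$. For integer $d$ it is the marginal of $\Sp^d$. Put
\[
\ell_d=-\int\ln(1-a)\,d\sigma_d(a).
\]

\begin{lemma}\label{L23}
Suppose that $\E[(1-a^2)f'(a)]\ge d\,\E[af(a)]$ for every balanced pair. Then
\begin{equation}\label{cx}
\E F(z\cdot\xi)\le\int F\,d\sigma_d
\end{equation}
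for every unit vector $z$ and every convex $F\in C([-1,1])$, and also for $F(a)=-\ln(1-a)$.
\end{lemma}

\begin{proof}
Using Bernstein polynomials and monotone convergence, we may assume that $F$ is a polynomial, convex on $[-1,1]$. Let $L_d=(1-a^2)\partial_a^2-da\,\partial_a$. This operator preserves the polynomials of degree at most $\deg F$, is symmetric in $L^2(\sigma_d)$, and has the eigenvalues $-l(l+d-1)$. Hence $F_s=e^{sL_d}F$ tends uniformly to $\int F\,d\sigma_d$ as $s\to\infty$.

The polynomial $h_s=e^{2(d+1)s}F_s''$ satisfies $\partial_sh_s=L_{d+4}h_s$. The right side is nonnegative at every minimum point of $h_s$ in $[-1,1]$, the endpoints included. So $\min h_s$ is nondecreasing, and each $F_s$ is convex.

Set $\Phi(s)=\max_z\E F_s(z\cdot\xi)$, and let $z_s$ be a maximizer. The pair $(z_s,F_s')$ is balanced, so
\[
\liminf_{\epsilon\downarrow0}\frac{\Phi(s+\epsilon)-\Phi(s)}{\epsilon}\ge\E\,(L_dF_s)(z_s\cdot\xi)\ge0 .
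\]
Being continuous, $\Phi$ is therefore nondecreasing. Thus $\Phi(0)\le\Phi(\infty)=\int F\,d\sigma_d$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $\rho$ solve \eqref{main} with $K=1$ and $0<N\le2n$. We must show that $\rho\equiv1$. Taking $f=1$ in \eqref{loop} gives $(N-n)\E\xi=0$. Together with the assumption made for $N=n$, this shows that $\rho$ is centered.

\begin{lemma}\label{L31}
One has $m\le\frac1{n-1}$, and \eqref{cx} holds with $d=n-2$.
\end{lemma}

\begin{proof}
By Lemmas \ref{L21} and \ref{L22}, every balanced pair satisfies
\[
\E[(1-a^2)f'(a)]\ge\Big(n-\frac{Nm}{1+m}\Big)\E[af(a)]\ge n\,\frac{1-m}{1+m}\,\E[af(a)].
\]
For $f(a)=a$ and an eigenvector for $m$, this reads $1-m\ge nm\frac{1-m}{1+m}$. As $m<1$, we get $m\le\frac1{n-1}$. Then $n\frac{1-m}{1+m}\ge n-2$, and Lemma \ref{L23} applies.
\end{proof}

Since $\int G\rho\,d\xi=\ell_n$, the equation can be written as
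\begin{equation}\label{log}
\ln\rho=N(G\rho-\ell_n)-\zeta,\qquad \zeta:=-\int\ln\rho\,d\xi\ge0 .
\end{equation}
Let $\rho_l$ be the component of degree $l$ of $\rho$. Multiplying \eqref{log} by $\rho-1$ and using $\rho_1=0$, we obtain
\begin{equation}\label{energy}
\int(\rho-1)\ln\rho\,d\xi=N\sum_{l\ge2}g_l\|\rho_l\|_2^2 .
\end{equation}
These facts suffice for $n\ge4$. In dimension three we first need to improve the bounds.

\begin{lemma}\label{L32}
If $n=3$, then $\frac15<\rho<8$ and $\rho_2\le1.536$.
\end{lemma}

\begin{proof}
Let $R=\max\rho\ge1$ and $r=\sqrt{5/(8R)}$. In the variable $s=\sqrt{(1-a)/2}$, define
\[
h=2\ln\frac rs+\frac{s^2}{r^2}-1\quad\text{for }s<r,\qquad h=0\quad\text{for }s\ge r .
\]
Then $h\ge0$. The function $-\ln(1-a)-h$ is convex in $a$, because it is $-\ln(1-a)$ continued by a tangent line. We have $d\sigma_1\ge\frac2\pi ds$ and $d\sigma_3\le\frac{16}\pi s^2ds$, while $\int h\,ds=\frac43r$ and $\int hs^2ds=\frac4{45}r^3$. Lemma \ref{L31} therefore gives
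\[
G\rho\le\ell_1-\int h\,d\sigma_1+R\int h\,d\sigma_3\le\ell_1-\frac{8r}{3\pi}+\frac{64Rr^3}{45\pi}=\ell_1-\frac{16r}{9\pi}\le\ell_1-\frac{0.447}{\sqrt R}.
\]
By Lemma \ref{const}, $\ell_1=\ln2$ and $\ell_3=\ln2-\frac12$. Since $N\le6$, \eqref{log} yields
\[
\ln R+2.68\,R^{-1/2}+\zeta\le3 .
\]
The function $\ln R+2.68R^{-1/2}$ exceeds $3$ for $R\ge8$, and its minimum is $2+2\ln1.34>2.58$. Hence $R<8$ and $\zeta<0.42$. Moreover $G\rho\ge0$, because $-\ln(1-a)\ge a$ and $\rho$ is centered. Thus $\ln\rho\ge-6\ell_3-0.42>-1.58>-\ln5$.

We can now write $\rho=\frac15+\frac45\rho'$ with a centered probability density $\rho'$. Let $z$ be an eigenvector for $m$. It is also an eigenvector for the corresponding number $m'$ of $\rho'$, and $m=\frac1{20}+\frac45m'$. Put $B=\frac12\E\frac{(a-b)^2}{1-\xi\cdot\eta}$. Identity \eqref{loop} with $f(a)=a$ says that $1-4m=N(B-m)$. Both sides are nonpositive, since $m\ge\frac14$. It follows that $1+2m\ge6B$.

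Averaging first over the rotations that fix $\eta$, we find
\[
\int_{\Sp^3}\frac{(a-b)^2}{1-\xi\cdot\eta}d\xi=\int_{\Sp^3}\Big[(1-\xi\cdot\eta)b^2+(1+\xi\cdot\eta)\frac{1-b^2}3\Big]d\xi=\frac{1+2b^2}3 .
\]
Expand $B$ bilinearly, and apply Lemma \ref{L22} only to the term that is quadratic in $\rho'$. This gives
\[
\frac{11}{10}+\frac85m'\ge\frac6{25}\Big(\frac14+\frac{4(1+2m')}3+\frac{16m'}{1+m'}\Big),
\]
that is, $4m'^2-9m'+3\ge0$. Hence $m'\le(9-\sqrt{33})/8<0.41$. The projection onto harmonics of degree two on $\Sp^3$ has the kernel $12(\xi\cdot\eta)^2-3$. So $\rho_2\le12m-3=\frac{48}5(m'-\frac14)\le1.536$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T1}]
We use that $\frac{\ln r}{r-1}$ is decreasing on $(0,\infty)$.\vspace{0.1cm}

\textbf{\textit{Case (i)}}: $n\ge4$. By Lemma \ref{L31}, \eqref{log} and Lemma \ref{const},
\[
\ln\rho\le2n(\ell_{n-2}-\ell_n)=\frac{2n}{(n-1)(n-2)}\le\frac43<\ln4 .
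\]
The left side of \eqref{energy} is thus at least $\frac{\ln4}3\|\rho-1\|_2^2$. By \eqref{eig}, the right side is at most $\frac2{n+1}\|\rho-1\|_2^2$. As $\frac{\ln4}3>\frac25$, we conclude that $\rho\equiv1$.\vspace{0.1cm}

\textbf{\textit{Case (ii)}}: $n=3$. Here $Ng_2\le\frac12$, and $Ng_l\le\frac15$ for $l\ge3$. With $\Psi(r)=(r-1)\ln r-\frac15(r-1)^2$, formula \eqref{energy} implies
\begin{equation}\label{Psi}
\int\Psi(\rho)d\xi\le0.3\,\|\rho_2\|_2^2 .
\end{equation}
On $(0,\frac52]$ we have $\Psi(r)\ge0.41(r-1)^2$, since $\frac23\ln\frac52>0.61$. On $[\frac52,8]$ we have $\Psi(r)\ge0.616(r-1)$, since the concave function $\ln r-\frac15(r-1)$ exceeds $0.616$ at both endpoints. Consequently
\[
\Psi(r)\ge y(r-1)-0.61y^2\qquad\text{for }0<r\le8,\quad y\le0.616 .
\]
By Lemma \ref{L32} we may take $r=\rho$ and $y=0.4\rho_2$. Integration gives $\int\Psi(\rho)\ge0.3024\|\rho_2\|_2^2$. Comparing with \eqref{Psi}, we get $\rho_2=0$, and then $\int\Psi(\rho)\le0$. Since $\Psi>0$ on $(0,8]\setminus\{1\}$, it follows that $\rho\equiv1$.
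\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $\rho$ solve \eqref{main}--\eqref{K} with $N>n$, dilated as in Theorem B(i). Let $(t,\theta)$ and $(s,\omega)$ be the cylindrical coordinates of $\xi$ and $\eta$, and abbreviate
\[
C=\cosh t,\quad S=\cosh s,\quad w=\theta\cdot\omega,\quad D=\cosh(t-s)-w,\quad I_k=\int_\R\cosh^{-k}t\,dt .
\]
Then $1-\xi\cdot\eta=D/(CS)$. The density of $\rho\,d\xi$ with respect to $dt\,d\theta$ is $U=I_n^{-1}C^{-n}\rho$, and
\begin{equation}\label{cyl}
\ln U(t,\theta)=-N\int\ln D\;U(s,\omega)\,ds\,d\omega+\text{const}.
\end{equation}
The function $U$ is even in $t$ and nonincreasing in $|t|$. Since $G\rho\in C^2$, both $U$ and its first derivatives are $O(e^{-N|t|})$. This justifies the integrations by parts below.

If $z\perp e_0$, then $(N-n)a+\nabla a\cdot\nabla\ln K=(N-n)a/(1-\xi_0^2)$. Taking $f=1$ in \eqref{loop}, we recover the identity
\begin{equation}\label{center}
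\E[C\theta]=0
\end{equation}
of \cite{LLWY}. Put $\mu=\E C\ge1$ and $\tau=\E\sinh^2t$. By \eqref{center},
\[
\tilde\rho(\theta)=\mu^{-1}\int_\R CU\,dt
\]
is a centered probability density on $\Sp^{n-1}$. We denote its expectation by $\tE$. In this section $m$ is the largest eigenvalue of $\tE[\theta\otimes\theta]$.

We also use the positive measure $d\pi=-\sinh s\,\partial_sU\,ds\,d\omega$. Integration by parts shows that its angular marginal is $\mu\tilde\rho$ and that $\int S\,d\pi=1+2\tau$.

\begin{lemma}\label{L41}
For all $n\ge3$ and $N>n$,
\begin{equation}\label{tail}
(N-2)(1+2\tau)\le N\mu^2 .
\end{equation}
Moreover, for $t>0$,
\begin{equation}\label{decay}
-\partial_t\ln U\ge N\sinh t\int\frac{d\pi(s,\omega)}{CS-w}\ge(N-2)\tanh t .
\end{equation}
\end{lemma}

\begin{proof}
Differentiate \eqref{cyl} in $t$, multiply by $U\sinh2t$, integrate and symmetrize. Using $D\le\cosh(t-s)+1$, we get
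\[
2\,\E\cosh2t=N\,\E\frac{\cosh(t+s)\sinh^2(t-s)}D\ge N\,\E\big[\cosh(t+s)(\cosh(t-s)-1)\big].
\]
The last expectation equals $\E\cosh2t-\mu^2$, which proves \eqref{tail}.

Next, move the $t$-derivative in \eqref{cyl} onto $U$ and use evenness:
\[
-\partial_t\ln U=N\int_{s>0}\ln\Big(\frac{CS-w+\sinh t\sinh s}{CS-w-\sinh t\sinh s}\Big)|\partial_sU|\,ds\,d\omega .
\]
The bound $\ln\frac{1+y}{1-y}\ge2y$ gives the first inequality in \eqref{decay}. By Cauchy--Schwarz and $\int w\,d\pi=0$, the integral in \eqref{decay} is at least $\mu^2/(C(1+2\tau))$. Now apply \eqref{tail}.
\end{proof}

For the rest of the section, $20\le n<N\le2n$. By \eqref{decay}, $C^{N-2}U$ is nonincreasing in $|t|$. Lemma \ref{const} then gives
\begin{equation}\label{tau}
\tau\le\frac1{N-4}\le\frac1{16},\qquad \mu\le1+\frac\tau2\le\frac{33}{32}.
\end{equation}
For fixed $\theta$, let $\langle\cdot\rangle_\theta$ be the average with respect to $CU(t,\theta)dt$, and put $\kappa=\frac{N-4}{N-5}$. The same lemma gives $\langle C^2\rangle_\theta\le\kappa$ and the last of the following bounds. The first two then follow from Jensen's inequality:
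\begin{equation}\label{cond}
\langle C\rangle_\theta\le\kappa^{1/2},\qquad\langle C^{-1/2}\rangle_\theta\ge\kappa^{-1/4},\qquad\langle\tanh^2t\rangle_\theta\le\frac1{N-2}.
\end{equation}

The next lemma keeps $\rho$ away from a pair of antipodal point masses. It is the step in which the exact value $\beta=1$ matters.

\begin{lemma}\label{L42}
One has $m<\frac25$.
\end{lemma}

\begin{proof}
Let $z\in\Sp^{n-1}$ be an eigenvector for $m$. Put $c=z\cdot\theta$, $c'=z\cdot\omega$ and $m_0=\E c^2$. Since $m=\mu^{-1}\E[Cc^2]$, \eqref{tau} gives $|m-m_0|\le\tau/2$. We bound $\tau$ from below and from above in terms of $1-m_0$.

Identity \eqref{loop} with $f(a)=a$ reads
\begin{equation}\label{second}
\E\Big[1-\frac{c^2}{C^2}\Big]+(N-n)m_0=\frac N2\,\E\frac{(cS-c'C)^2}{CSD}.
\end{equation}
The first term is at most $1-m_0+\tau$. By \eqref{center}, $\E[(cS-c'C)(c-c')]=2m_0\mu$. By evenness, \eqref{center} and the choice of $z$,
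\begin{align*}
\E[(c-c')^2CSD]&=2\,\E[c^2C^2]\,\E C^2-2(\E[cC^2])^2+2(\E[c^2C])^2\\
&\le2\,\E[c^2C^2]\,(1+\tau+m_0)\le2(m_0+\tau)(1+m_0+\tau).
\end{align*}
By Cauchy--Schwarz, the right side of \eqref{second} is therefore at least
\[
\frac{Nm_0^2}{(m_0+\tau)(1+m_0+\tau)}\ge N\Big(\frac{m_0}{1+m_0}-\tau\Big),
\]
where we used convexity in $\tau$. Rearranging, we obtain
\begin{equation}\label{B1}
(N+1)\tau\ge(1-m_0)\Big(\frac{nm_0}{1+m_0}-1\Big)+(2n-N)\frac{m_0^2}{1+m_0}.
\end{equation}

For the upper bound, note that $\int(1+w)d\pi=\mu$. So \eqref{decay} and Cauchy--Schwarz give
\[
N\mu^2\sinh^2t\le(-\sinh t\,\partial_t\ln U)\int(1+w)^2(CS-w)\,d\pi(s,\omega).
\]
We integrate this against $U$, and use
\[
(1+w)^2(CS-w)\le4(CS-1)+1+w-w^2-w^3 .
\]
Here $\tE w=0$, $\tE w^2\ge m^2$ and $\tE w^3=|\tE\,\theta^{\otimes3}|^2\ge0$. Hence
\[
N\mu^2\tau\le4\big((1+2\tau)^2-\mu^2\big)+\mu^2(1-m^2).
\]
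Divide by $\mu^2\ge1$. Since $16\tau(1+\tau)\le17\tau$ and $1-m^2\le2(1-m_0)+\tau$, we get
\[
(N-18)\tau\le2(1-m_0).
\]
This also gives $19\tau<(2n-18)\tau\le2(1-m_0)+(2n-N)/16$. Adding the two inequalities,
\[
(N+1)\tau<4(1-m_0)+\frac{2n-N}{16}.
\]
If $m_0\ge\frac13$, this contradicts \eqref{B1}, because $n\ge20$. Hence $m<\frac13+\frac1{32}<\frac25$.
\end{proof}

\begin{lemma}\label{L43}
One has $m\le\frac1{n-6}$, and $\tilde\rho$ satisfies \eqref{cx} with $d=n-7$.
\end{lemma}

\begin{proof}
Let $(z,f)$ be balanced for $\tilde\rho$. Define $c,c'$ as above, and let $\delta_f=\frac12(f(c)-f(c'))(c-c')$. Since $\tilde\rho$ is centered, we may subtract $f(0)$ from $f$ and so assume that $cf(c)\ge0$. Applying the divergence theorem to $Uf(c)\nabla_\theta c$, as in Lemma \ref{L21}, we obtain
\[
\E\Big[(1-c^2)f'(c)-(n-1)cf(c)+Ncf(c)\frac{1-w}D\Big]=N\,\E\frac{\delta_f}D .
\]
As $1-w\le D$ and $C\ge1$, the left side is at most
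\[
\mu\,\tE\big[(1-c^2)f'(c)+(N-n+1)cf(c)\big].
\]
For the right side, evenness, \eqref{cond} and Lemma \ref{L22} give
\begin{gather*}
\E[\delta_f\sqrt{CS}]\ge\mu^2\kappa^{-1/2}\,\tE[cf(c)],\\
\E[\delta_fCSD]=\E[\delta_f(C^2S^2-CSw)]\le\mu^2(\kappa+m)\,\tE[cf(c)].
\end{gather*}
By Cauchy--Schwarz, $\E[\delta_f/D]\ge\mu^2\,\tE[cf(c)]/(\kappa(\kappa+m))$. Furthermore $\frac1{\kappa(\kappa+m)}\ge\frac1{1+m}-\frac2{N-4}$ and $\frac{2N}{N-4}\le\frac52$. Altogether,
\begin{equation}\label{drift}
\tE[(1-c^2)f'(c)]\ge\Big(n-\frac72-\frac{2nm}{1+m}\Big)\tE[cf(c)].
\end{equation}

For $f(c)=c$ and an eigenvector for $m$, this says that $m\big(n-\frac52-\frac{2nm}{1+m}\big)\le1$. The left side is concave in $m$, and it exceeds $1$ both at $m=\frac1{n-6}$ and at $m=\frac25$. Lemma \ref{L42} therefore forces $m\le\frac1{n-6}$. Then $\frac{2nm}{1+m}\le\frac{2n}{n-5}\le\frac83$, so the coefficient in \eqref{drift} is at least $n-7$. Lemma \ref{L23} finishes the proof.
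\end{proof}

\begin{lemma}\label{L44}
One has $U\le5\,I_{N-2}^{-1}\,C^{2-N}$.
\end{lemma}

\begin{proof}
By \eqref{decay} it suffices to consider $t=0$, that is, $\xi=(0,z)$. Let $c'=z\cdot\omega$ and $h(a)=-\ln(1-a)-a$. The function $h$ is convex and nonnegative with $h(0)=0$, so $h(c'/S)\le Sh(c')$. Using \eqref{center}, \eqref{cond} and Lemma \ref{L43}, we obtain
\[
G\rho(0,z)=\E\,h(c'/S)-\E[c'S\tanh^2s]\le\mu\Big(\ell_{n-7}+\frac{\sqrt m}{N-2}\Big).
\]
By Lemma \ref{const}, $N\ell_{n-7}\le\frac{2n}{2n-15}\le\frac85$. Hence
\[
NG\rho(0,z)\le\frac{33}{32}\Big(\frac85+\frac{10}{9\sqrt{14}}\Big)<2 .
\]

We also need a lower bound for $Z$. The probability measure $I_nI_N^{-1}K\,d\xi$ is invariant under $\xi\mapsto-\xi$. Its second moment matrix has the eigenvalues $\frac1{N+1}$ and $\frac N{n(N+1)}$. Since $-\ln(1-a^2)\ge a^2$, the mean of $G\rho$ for this measure is at least $\frac1{2(N+1)}$. Jensen's inequality gives $I_nZ\ge I_Ne^{10/21}$. Consequently
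\[
I_{N-2}\,U(0,z)\le\frac{N-1}{N-2}\,e^{2-10/21}\le\frac{19}{18}\,e^{32/21}<5. \qedhere
\]
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T2}]
Fix $O\in O(n)$. Put $U_O(t,\theta)=U(t,O\theta)$, $V=U-U_O$ and
\[
J=I_{N-2}\int C^{N-2}V^2\,dt\,d\theta<\infty .
\]
Each $V(t,\cdot)$ has mean zero; let $\|V(t)\|$ be its $L^2$ norm. Lemma \ref{L44} and \eqref{cyl} give
\begin{equation}\label{final}
\frac J5\le\int V(\ln U-\ln U_O)=-N\iint\ln\Big(1-\frac w{\cosh(t-s)}\Big)V(t,\theta)V(s,\omega).
\end{equation}
We expand the kernel as $\sum_{j\ge1}j^{-1}w^j\cosh^{-j}(t-s)$.

Each $w^j$ is a positive semidefinite kernel on $\Sp^{n-1}$. So, for fixed $t$ and $s$, the eigenvalues of the sum over $j\ge2$ lie between zero and those of $-\ln(1-w)-w$. By \eqref{eig} on $\Sp^{n-1}$, the latter equal $\frac1{n-1}-\frac1n$ in degree one and are at most $\frac1{n(n-1)}$ in higher degrees. The terms $j\ge2$ therefore contribute at most
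\[
\frac N{n(n-1)}\Big(\int\|V(t)\|dt\Big)^2\le\frac{2J}{n-1}.
\]

For $j=1$, put $Y(t)=\int\theta V(t,\theta)d\theta$. Then $|Y(t)|\le n^{-1/2}\|V(t)\|$, and $\int CY\,dt=0$ by \eqref{center}. There is a probability measure $\nu$ on $\R$ with $1/\cosh t=\int e^{iyt}d\nu(y)$. The function $y\mapsto e^{iyt}-C$ has norm $|\sinh t|$ in $L^2(\nu)$. By Minkowski's inequality and Lemma \ref{const}, the term $j=1$ contributes
\[
N\Big\|\int(e^{iyt}-C)Y(t)dt\Big\|_{L^2(\nu)}^2\le\frac Nn\Big(\int|\sinh t|\,\|V(t)\|dt\Big)^2\le\frac{NJ}{n(N-4)}.
\]
Now \eqref{final} gives $\frac15J\le(\frac2{19}+\frac1{16})J$, so $J=0$. As $O$ was arbitrary, $U$ is radial. Uniqueness follows from Theorem B(ii).
\end{proof}

\section{Proof of Theorem \ref{T3}}

Let $n\ge3$ and $N>2n$, with $K$ as in \eqref{K}. Let $\rho_*$ be the radial solution that is even in $t$, and let $U_*$ be its cylindrical density. By Theorem B(ii), it suffices to find another solution that is even in $t$.

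Let $X$ be the Banach space of continuous functions on $\Sp^n$ that depend only on $\xi_0^2$ and $\xi_1^2$. Let $\mathcal P\subset X$ be the closed convex set of probability densities for which $U$ is nonincreasing in $|t|$. For $\lambda\ge0$ define
\[
T_\lambda\rho=\frac{Ke^{\lambda\xi_1^2+NG\rho}}{\int Ke^{\lambda\xi_1^2+NG\rho}d\xi}.
\]
This is a completely continuous homotopy on $X$. It preserves $\mathcal P$. Indeed, $\xi_1^2=\theta_1^2/C^2$ is nonincreasing in $|t|$, and convolution in $t$ with $-\ln D$ preserves the class of even functions that are nonincreasing in $|t|$.

\begin{lemma}\label{L51}
The set of pairs $(\lambda,\rho)\in[0,\infty)\times\mathcal P$ with $T_\lambda\rho=\rho$ is bounded.
\end{lemma}

\begin{proof}
Suppose that $\lambda_j+\|\rho_j\|_\infty\to\infty$ along a sequence of such pairs. We may assume that $\rho_j\,d\xi$ converges weakly to a probability measure $\nu$.

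In the proof of \eqref{tail}, the factor $e^{\lambda\xi_1^2}$ adds a term of favorable sign. So \eqref{tail} holds for $\rho_j$, and $\mu^2\le1+\tau$ gives $\tau\le2/(N-4)$. Hence $\nu$ has no atom at $\pm e_0$. Monotonicity gives $\int U_j\,d\theta\le1/(2|t|)$, which excludes atoms with $t\ne0$. Since $n\ge3$, rotational invariance now leaves $\pm e_1$ as the only possible atoms. By Lemma \ref{BM}, $e^{NG\rho_j}$ is bounded in $L^1$ on compact sets that avoid $\pm e_1$.

We claim that $\nu$ is concentrated on $\{\pm e_1\}$. Let $Z_j$ be the denominator of $T_{\lambda_j}\rho_j$. As $G\rho_j\ge-\ln2$, we have $Z_j\ge c_\epsilon e^{(1-\epsilon)\lambda_j}$ for every $\epsilon\in(0,1)$, with $c_\epsilon>0$. This proves the claim if $\lambda_j$ is unbounded.

Suppose that $\lambda_j$ is bounded. If $\nu(\{e_1\})<\frac n{2N}$, then Lemma \ref{BM} bounds $\rho_j$ in $L^r$ for some $r>1$. Then $G\rho_j$ and $\rho_j$ are uniformly bounded, contrary to our assumption. So $\nu(\{e_1\})\ge\frac n{2N}$, and $e^{NG\nu}$ dominates a positive multiple of $|\xi-e_1|^{-n}$. Since $\liminf G\rho_j\ge G\nu$, Fatou's lemma gives $Z_j\to\infty$. The claim follows in this case too.

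By symmetry, each of $\pm e_1$ has mass $\frac12$. Apply \eqref{loop} with the weight $Ke^{\lambda_j\xi_1^2}$, $z=e_1$ and $f(a)=a$. Dropping nonnegative terms, we get
\[
(N-n)\,\E\xi_1^2\le\frac N2\,\E\frac{(\xi_1-\eta_1)^2}{1-\xi\cdot\eta}.
\]
The last kernel is bounded by $2$. It tends to $0$ at $\pm(e_1,e_1)$ and to $2$ at $\pm(e_1,-e_1)$. In the limit we obtain $N-n\le N/2$, which contradicts $N>2n$.
\end{proof}

\begin{lemma}\label{L52}
If $\mathrm{Id}-DT_0(\rho_*)$ is injective on $X$, then $T_0$ has a fixed point in $\mathcal P\setminus\{\rho_*\}$.
\end{lemma}

\begin{proof}
We use the fixed point index on closed convex sets \cite[Section 11]{Am}. By Lemma \ref{L51} and homotopy invariance, $T_0$ has index zero on the intersection of $\mathcal P$ with a large ball.

For $\rho\in X$, the function $\partial_tG(\rho-\rho_*)=\nabla\xi_0\cdot\nabla G(\rho-\rho_*)$ is $C^1$ and odd in $\xi_0$. It is therefore bounded by a constant times $\|\rho-\rho_*\|_\infty|\tanh t|$. In view of \eqref{decay} for $U_*$, the map $T_0$ sends a whole $X$-neighborhood of $\rho_*$ into $\mathcal P$. By the permanence property, the index of $\rho_*$ in $\mathcal P$ equals its Leray--Schauder index in $X$, which is $\pm1$. Additivity now gives another fixed point.
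\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T3}]
By Lemma \ref{L52}, we may assume that $DT_0(\rho_*)$ has the eigenvalue $1$. Then there is a nonzero $\phi\in X$ with
\[
\phi=NG(\rho_*\phi)+\text{const},\qquad\int\rho_*\phi\,d\xi=0 .
\]
This is a bounded solution of the linearized equation. Its radial part is even in $t$, while $1+x\cdot\nabla u_0$ is odd. So the radial part vanishes by Theorem B(ii). Since $\phi$ is even in $\theta$, it has a nonzero coefficient $\varphi_l(t)$ of some even degree $l\ge2$. This coefficient satisfies
\[
\varphi_l=Nk_l*(U_*\varphi_l),\qquad k_l(t)=\sum_{j\ge1}\frac{c_{j,l}}{j\cosh^jt},
\]
where $c_{j,l}$ is the eigenvalue of the kernel $w^j$ in degree $l$. In particular $\varphi_l$ decays exponentially, so $\beta=\beta_{n,l}$. This was excluded for $n=3,4$.

Let $n\ge5$. By the Funk--Hecke formula,
\[
c_{j,l}=\frac{j!\,\Gamma(n/2)}{2^j\,(\frac{j-l}2)!\,\Gamma(\frac{j+l+n}2)}\quad\text{if }j-l\in\{0,2,4,\dots\},
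\]
and $c_{j,l}=0$ otherwise. Hence $0<k_l\le k_2$. Testing with $|\varphi_l|$ shows that the compact self-adjoint operator $\varphi\mapsto Nk_2*(U_*\varphi)$ on $L^2(U_*dt)$ has largest eigenvalue $\gamma\ge1$. Its kernel is positive and bounded, so there is a corresponding eigenfunction $\varphi$ that is positive, bounded and even.

Let $H=\theta_1^2+\theta_2^2-\frac2n$, a harmonic of degree two. The variable $\theta_1^2+\theta_2^2$ has the beta distribution with parameters $1$ and $\frac n2-1>1$, so $\int H^3d\theta>0$. For the functional $\mathcal F$ of Lemma \ref{min},
\[
\mathcal F\big(U_*(1+\epsilon\varphi H)\big)=\mathcal F(U_*)+\frac{\epsilon^2}2(1-\gamma)\int U_*\varphi^2H^2-\frac{\epsilon^3}6\int U_*\varphi^3H^3+O(\epsilon^4).
\]
This is less than $\mathcal F(U_*)$ for small $\epsilon>0$. The minimizer in Lemma \ref{min} is therefore a solution that is even in $t$ and different from $U_*$.
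\end{proof}

\noindent\textbf{Remark.} The proofs of Lemmas \ref{L51} and \ref{L52} also apply with $K=1$ and $\rho_*=1$, in the space of functions of $\xi_1^2$. There one can use the Leray--Schauder degree directly, because symmetry alone confines the atoms to $\pm e_1$. By \eqref{eig}, the constant solution is nondegenerate in this space for $N<n(n+1)$. So \eqref{mf} has nonconstant solutions whenever $\frac1{n+1}<\alpha<\frac12$.

\section{Appendix: Some auxiliary lemmas}

The first lemma is the Brezis--Merle estimate \cite{BM} for the operator $G$.

\begin{lemma}\label{BM}
Let probability densities $\rho_j$ on $\Sp^n$ converge weakly to a measure $\nu$. Let $A>0$ and $\nu(\{\bar\xi\})<\frac n{2A}$. Then, for large $j$, the functions $e^{AG\rho_j}$ are bounded in $L^1$ on a fixed neighborhood of $\bar\xi$.
\end{lemma}

\begin{proof}
Choose a ball $B$ centered at $\bar\xi$ and $r<\frac n{2A}$ such that $\int_B\rho_j\le r$ for large $j$. On a smaller concentric ball, the mass outside $B$ contributes a bounded amount to $G\rho_j$. By Jensen's inequality, $e^{AG(\rho_j1_B)}$ is at most an average over $\eta$ of $\big(\frac2{1-\xi\cdot\eta}\big)^{Ar}$. This function is integrable in $\xi$, because $2Ar<n$.
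\end{proof}

\begin{lemma}\label{const}
(i) One has $\ell_1=\ln2$, $\ \ell_d-\ell_{d+2}=\frac1{d(d+1)}$ and $\ell_d\le\frac1{2d-1}$.

(ii) Let $k>2$. Then $I_{k-2}=\frac{k-1}{k-2}I_k$. If $W$ is an even probability density on $\R$ and $W\cosh^kt$ is nonincreasing in $|t|$, then
\[
\int W\sinh^2t\,dt\le\frac1{k-2},\qquad\int W\tanh^2t\,dt\le\frac1{k+1}.
\]
\end{lemma}

\begin{proof}
Differentiating the beta integral gives $\ell_d=\psi(d)-\psi(d/2)-\ln2$, where $\psi=\Gamma'/\Gamma$. This yields the two identities in (i), and $\ell_d\to0$ as $d\to\infty$. The bound follows by telescoping $\frac1{d(d+1)}\le\frac1{2d-1}-\frac1{2d+3}$.

The recursion in (ii) is an integration by parts. It shows that both inequalities are equalities for $W=I_k^{-1}\cosh^{-k}t$. The general case follows from Chebyshev's integral inequality for monotone functions of $|t|$.
\end{proof}

\begin{lemma}\label{min}
Let $n\ge4$ and $N>n$. Consider the probability densities $U$ on $\R\times\Sp^{n-1}$ that are even in $t$, are invariant under $O(2)\times O(n-2)$, and satisfy $\int|t|U<\infty$. On this class,
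\[
\mathcal F(U)=\int U\ln U+\frac N2\iint\ln D\;U(t,\theta)U(s,\omega)
\]
attains its minimum. Every minimizer solves \eqref{cyl}, and thus defines a solution of \eqref{main}--\eqref{K}.
\end{lemma}

\begin{proof}
We may replace $\ln D$ by its average $k$ over the symmetry group. Each orbit in $\Sp^{n-1}$ projects onto a sphere of positive dimension and of radius at least $2^{-1/2}$. The invariant measure on the orbit therefore gives mass $O(r)$ to balls of radius $r$, uniformly in the orbit. It follows that $k-\max\{|t|,|s|\}$ is bounded and continuous. Write
\[
\mathcal F(U)=\int U\ln(Ue^{|t|})+\frac12\iint\big(Nk-|t|-|s|\big)U(t,\theta)U(s,\omega).
\]
The first term is an entropy relative to a finite measure. It is bounded below, and its sublevel sets are weakly compact in $L^1$. The kernel of the second term is continuous and at least $(N-2)\max\{|t|,|s|\}-\text{const}$. So both terms are weakly lower semicontinuous, and a minimizer $U$ exists.

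Put $W=\int k\,U\,ds\,d\omega=|t|+O(1)$ and $\hat U=e^{-NW}/\int e^{-NW}$. Then $\hat U$ is admissible. By convexity of the entropy,
\[
\mathcal F\big((1-\epsilon)U+\epsilon\hat U\big)\le\mathcal F(U)-\epsilon\int U\ln(U/\hat U)+O(\epsilon^2).
\]
Minimality forces $\int U\ln(U/\hat U)\le0$. Hence $U=\hat U$, which is \eqref{cyl}.
\end{proof}

\end{document}
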